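# Prescribed bimodule categories, and a half-line of irreducible hyperfinite subfactors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brothier, Hartglass and Penneys realized every countably generated rigid $C^*$-tensor category by bifinite bimodules over $L(\mathbb F_\infty)$. We sharpen this in two directions. First, every such realization extends to a $II_1$ factor which has no other bifinite bimodules. Second, for every real $\delta\ge 2600$, the Temperley–Lieb–Jones category with loop parameter $\delta$ is realized over the hyperfinite $II_1$ factor $R$. In particular, the set of indices of irreducible subfactors of $R$ contains a half-line.

## 1 Introduction

Jones determined the possible indices of $II_1$ subfactors in [Jo], and asked which of them occur for irreducible subfactors of the hyperfinite factor $R$. This is an instance of a realization problem for tensor categories. Write $\mathsf{Bim}(M)$ for the category of bifinite bimodules over a $II_1$ factor $M$. A *realization* over $M$ of a rigid $C^*$-tensor category $\mathsf C$ is a fully faithful unitary tensor functor $\mathsf C\to\mathsf{Bim}(M)$. Our categories have simple unit, direct sums and subobjects.

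Following Popa–Shlyakhtenko [PS] and Yamagami [Ya], Brothier, Hartglass and Penneys proved that every countably generated $\mathsf C$ has a realization over $L(\mathbb F_\infty)$ [BHP]. Giorgetti and Yuan treated uncountable categories, using nonseparable factors [GY]. Such a realization is far from exhausting $\mathsf{Bim}(L(\mathbb F_\infty))$, which raises the first question.

**Question 1.1.** Which categories are equivalent to $\mathsf{Bim}(M)$ for some $II_1$ factor $M$?

Known cases include the trivial category [Va], representation categories of compact groups [FV], and unitary fusion categories [FR]. We obtain all countably generated categories.

**Theorem 1.2.** *Let $\mathsf C$ be a countably generated rigid $C^*$-tensor category. Then $\mathsf C\simeq\mathsf{Bim}(M)$ for a separable $II_1$ factor $M$. More precisely, for every realization of $\mathsf C$ over $N=L(\mathbb F_\infty)$, there is an irreducible inclusion $N\subset M$ such that $X\mapsto X\otimes_NL^2(M)$ gives a unitary tensor equivalence $\mathsf C\to\mathsf{Bim}(M)$.*

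The second question is the one which motivates [BHP].

**Question 1.3.** Which categories can be realized over $R$?

Amenable categories can [HY]. The basic nonamenable case is the Temperley–Lieb–Jones category $\mathsf{TLJ}(\delta)$, $\delta>2$, on one unoriented strand. Realizing it produces an irreducible hyperfinite subfactor of index $\delta^2$.

Hyperfinite subfactors with Temperley–Lieb–Jones standard invariant were found at particular indices by Ocneanu, Schou [Sc], Bisch [Bi], Stojanovic [St] and Bisch–Cáceres [BC]. Recently Kitamura obtained every integer index $\ge4$ [Ki]. To our knowledge, only countably many indices of irreducible hyperfinite subfactors were known.

**Theorem 1.4.** *For every real $\delta\ge2600$, the category $\mathsf{TLJ}(\delta)$ has a realization over $R$.*

**Corollary 1.5.**

1. *Every real number $\ge 2600^2$ is the index of an irreducible subfactor of $R$ with Temperley–Lieb–Jones standard invariant.*
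2. *The colored Temperley–Lieb category with countably many colors and all loop parameters $\ge2600$ has a realization over $R$.*

**Remark 1.6.** We do not settle Question 1.3 in general, and we have not optimized the constant. Popa conjectures that the index of an irreducible subfactor of $R$ is always the square norm of a graph [Po2]. If so, the largest possible half-line is $[2+\sqrt5,\infty)$. Our method needs graphs with many loops and does not reach this bound.

The paper has three parts.

1. In Section 2 we build a bimodule over a hyperfinite algebra from operator-valued connections on an infinite graph. We show that one connection which links all vertices suffices to realize $\mathsf{TLJ}(\delta)$.
2. In Section 3 we construct such a connection. This is the main new ingredient. Edges are coupled only to loops, and the leftover space is filled using a telescoping identity on the circle.
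3. In Section 4, which is independent of Sections 2 and 3, we prove Theorem 1.2. We combine the amalgamated free products of [Po1, Ya] with the idea of Fernández Quero, Ioana and Tan [FIT] of gluing two property (T) factors along a generic copy of $R$.

## 2 Weighted graphs and connections

The framework here is a version, with $II_\infty$ coefficients, of Ocneanu's connections and compactness argument [Oc]. See [Sc] for infinite graphs and [DY] for weighted graphs. Throughout, $F$ denotes a hyperfinite $II_\infty$ factor with a fixed trace $\operatorname{Tr}$.

### 2.1 Definitions

**Definition 2.1.** A *weighted graph of modulus $\delta$* consists of a countable directed graph $(V,E,s,t)$, an involution $e\mapsto\bar e$ of $E$ exchanging $s$ and $t$, and weights $\mu_v>0$ such that
$$\sum_v\mu_v^2=1\quad\text{and}\quad \sum_{s(e)=v}w(e)=\delta\ \text{ for all } v,\qquad\text{where } w(e)=\mu_{t(e)}/\mu_{s(e)}.$$
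A loop may be *self-conjugate*, meaning $\bar e=e$. Since $w(e)w(\bar e)=1$, we have $\delta^{-1}\le w(e)\le\delta$, so degrees are bounded.

**Definition 2.2.** A *connection* consists of projections $z_{uv}\in F$ for $u,v\in V$, and operators $U(e,f)\in z_{s(e)s(f)}Fz_{t(e)t(f)}$ for $e,f\in E$, satisfying the following.

- **(C0)** $\sum_v\operatorname{Tr}(z_{uv})\mu_v=\mu_u$ and $\sum_u\mu_u\operatorname{Tr}(z_{uv})=\mu_v$.
- **(C1)** Let $U_{uv}$ be the matrix with entry $U(e,f)$ in row $f\in t^{-1}(v)$ and column $e\in s^{-1}(u)$. Then $U_{uv}^*U_{uv}=\operatorname{diag}(z_{t(e)v})$ and $U_{uv}U_{uv}^*=\operatorname{diag}(z_{us(f)})$.
- **(C2)** $U(\bar e,\bar f)=\sqrt{w(f)/w(e)}\;U(e,f)^*$.

The *identity connection* has $z_{uv}=\delta_{u,v}z$ and $U(e,f)=\delta_{e,f}z$, where $\operatorname{Tr}(z)=1$.

For paths $\gamma=e_1\cdots e_m$ and $\gamma'=f_1\cdots f_m$, put $U(\gamma,\gamma')=U(e_1,f_1)\cdots U(e_m,f_m)$. For $m=0$, put $U(u,v)=z_{uv}$. Let $\mathcal L_m$ be the Hilbert space of functions $c$ on paths of length $m$ which vanish off the closed paths, with $\|c\|^2=\sum_\gamma\mu_{s(\gamma)}^2|c(\gamma)|^2$. We call $c$ *flat* if
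$$\sum_{s(\gamma)=u}c(\gamma)\,U(\gamma,\gamma')=c(\gamma')\,z_{us(\gamma')}\qquad\text{for all }u\text{ and }\gamma'.\tag{2.1}$$

### 2.2 The bimodule associated to a family of connections

Let $U_1,U_2,\dots$ be connections, and let $U_0$ be the identity connection. Choose nonzero projections $q_i\in R$ with sum $1$ and $\operatorname{tr}(q_0)=1/2$. Then $U=\sum_iU_i\otimes q_i$ is a connection, and $c$ is flat for $U$ exactly when it is flat for every $U_i$. After tensoring with matrix units of $B(\ell^2(V\times V))$, we may assume that the $z_{uv}$ are mutually orthogonal.

Put $F_n=F^{\otimes(n+1)}$. Choose orthogonal projections $p^0_v\in F_0$ of trace $\mu_v$, and set $p_v^{n+1}=\sum_up_u^n\otimes z_{uv}$. These are again orthogonal, with trace $\mu_v$.

Let $X_n^m$ be the space of bounded families $x=(x_\gamma)$, indexed by the paths of length $m$, with $x_\gamma\in p^n_{s(\gamma)}F_np^n_{t(\gamma)}$. We multiply by concatenation: $(xy)_{\gamma\eta}=x_\gamma y_\eta$. The algebra $A_n=X_n^0$ is a direct sum of copies of $R$, with tracial state $\tau(a)=\sum_v\mu_v\operatorname{Tr}(a_v)$. The $A_n$-bimodule $X_n^m$ has the $A_n$-valued inner product
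$$\langle x|y\rangle_v=\sum_{t(\gamma)=v}x_\gamma^*y_\gamma .$$
The *cup* $r\in X_n^2$ has entries $r_{e\bar e}=w(e)^{1/2}p^n_{s(e)}$, and all its other entries are zero.

A *basis* is a finite family $\xi_i\in X_n^1$ with $\sum_i\xi_{i,e}\xi_{i,e'}^*=\delta_{e,e'}p^n_{s(e)}$ whenever $t(e)=t(e')$. Then $x=\sum_i\xi_i\langle\xi_i|x\rangle$ for all $x\in X_n^1$. A basis exists because $\bigoplus_{t(e)=v}p^n_{s(e)}$ has trace $\delta\operatorname{Tr}(p_v^n)$.

Define $\iota\colon X_n^m\to X_{n+1}^m$ by
$$\iota(x)_{\gamma'}=\sum_\gamma x_\gamma\otimes U(\gamma,\gamma').$$
The sum converges strongly, since boundedly many $\gamma$ share a source or a target.

**Lemma 2.3.** *The map $\iota$ preserves products, inner products, $\tau$, the cup, and bases.*

*Proof.* Multiplicativity is immediate, and $\tau$ is preserved by (C0). Iterating the first identity of (C1) gives
$$\sum_{t(\gamma')=v}U(\gamma_1,\gamma')^*U(\gamma_2,\gamma')=\delta_{\gamma_1,\gamma_2}z_{t(\gamma_1)v}\qquad\text{if }s(\gamma_1)=s(\gamma_2),$$
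so inner products are preserved. For $t(f)=t(f')$, the second identity gives
$$\sum_e p^n_{s(e)}\otimes U(e,f)U(e,f')^*=\delta_{f,f'}\,p^{n+1}_{s(f)}.$$
The left side equals $\sum_i\iota(\xi_i)_f\,\iota(\xi_i)_{f'}^*$. By (C2), it also equals $w(f')^{-1/2}\iota(r)_{f\bar f'}$. $\square$

Let $N$ be the tracial inductive limit of the $A_n$. It is separable, diffuse and hyperfinite. Let $\mathcal H_m$ be the completion of $\bigcup_nX^m_n$ for $\tau(\langle\cdot|\cdot\rangle)$, and put $\mathcal H=\mathcal H_1$.

A basis in $X_0^1$ identifies $\mathcal H$ with a finitely generated right $N$-module. For $a\in A_n$,
$$\sum_i\tau(\langle\xi_i|a\xi_i\rangle)=\sum_e\mu_{t(e)}\operatorname{Tr}(a_{s(e)})=\delta\,\tau(a),$$
so the left action also extends normally to $N$. Multiplication gives an isometry $\mathcal H^{\otimes_Nm}\to\mathcal H_m$, which is onto by the basis identity.

The cup is $N$-central, and $\langle r|r\rangle=\delta$. It satisfies the zig-zag relation because $w(e)w(\bar e)=1$. Thus, for $\delta\geq2$, we have a unitary tensor functor on $\mathsf{TLJ}(\delta)$ which sends the strand to $\mathcal H$.

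For $c\in\mathcal L_m$, let $j_n(c)=(c(\gamma)p^n_{s(\gamma)})_\gamma$. Then $j_n$ is an isometry from $\mathcal L_m$ onto the $A_n$-central vectors in the completion of $X^m_n$.

**Lemma 2.4.** *The $N$-central vectors of $\mathcal H_m$ are exactly the $j_0(c)$ with $c$ flat.*

*Proof.* Equation (2.1) says that $\iota j_n(c)=j_{n+1}(c)$. So flat functions give central vectors.

The contraction $T=j_{n+1}^*\iota j_n$ of $\mathcal L_m$ does not depend on $n$, since its matrix entries involve only $\mu$ and $\operatorname{Tr}U(\gamma,\gamma')$. As $U_0$ has weight $1/2$, we have $T=(1+S)/2$ for a contraction $S$. Hence
$$\|T^{k+1}-T^k\|\le2^{-k-1}\sum_j\left|\tbinom kj-\tbinom k{j-1}\right|\longrightarrow0 .$$

Let $\xi$ be central. Its projection onto the completion of $X_n^m$ is $A_n$-central, so it equals $j_n(c_n)$ with $\|c_n\|\le\|\xi\|$ and $c_n=T^*c_{n+1}$. For every $k$,
$$c_n-c_{n+1}=(T^{k+1}-T^k)^*c_{n+k+1}.$$
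So all $c_n$ equal a single $c$. The projections of $\xi$ onto these increasing subspaces have the same norm, so they all equal $\xi$. Thus $c$ is flat. $\square$

### 2.3 When the flat functions are Temperley–Lieb

**Definition 2.5.** Let $\Gamma_0$ be a weighted graph which has an edge that is not a loop. Suppose that every vertex carries a loop and that all loops are self-conjugate. A connection on $\Gamma_0$ is *mixing* if every $z_{uv}$ is nonzero, and $U(e,f)=0$ unless $e$ or $f$ is a loop.

**Proposition 2.6.** *If some $\Gamma_0$ of modulus $\delta-2$ has a mixing connection $U$, then $\mathsf{TLJ}(\delta)$ has a realization over $R$.*

*Proof.* Add two loops $\ell_v\neq\bar\ell_v$ at each vertex. This gives a graph $\Gamma$ of modulus $\delta$ with edge set $E$. Apply Section 2.2 to the following connections on $\Gamma$. In (b) and (c), the $z_{uv}$ are those of the identity connection.

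- **(a)** The connection $U$, extended by $U(\ell_u,\ell_v)=U(\bar\ell_u,\bar\ell_v)=z_{uv}$ and by zero on the other new pairs.
- **(b)** The connection $(e,f)\mapsto\delta_{e,f}\rho(e)$, where $\rho$ embeds $\mathbb G=\langle E\mid e\bar e=1\rangle$ in the unitary group of $zFz\cong R$. Such a $\rho$ exists because $\mathbb G$ is a countable free product of cyclic groups, hence residually finite.
- **(c)** For each $v$, the connections given by a countable dense set of scalar unitary matrices $O$, indexed by the loops at $v$, with $O(\bar e,\bar f)=\overline{O(e,f)}$. They are extended by the identity on all other edges.

Let $\mathcal P_m$ be the space of flat functions. By (b), they are supported on paths which are trivial in $\mathbb G$, so $\mathcal P_m=0$ for odd $m$. By (c), they are invariant under the orthogonal group of the loops at each vertex, for the form $(e,f)=\delta_{e,\bar f}$. By (a), $\mathcal P_0=\mathbb C$. So $N$ is a factor, and $N\cong R$.

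By Lemma 2.4 and Frobenius reciprocity, it remains to show that $\mathcal P_{2a}$ is spanned by Temperley–Lieb diagrams for all $a$. Assume this for some $a\geq0$, and let $c\in\mathcal P_{2a+2}$. We omit the vertex from $\ell_v$.

*Step 1.* For $0\le i\le a$, define a function on the paths of length two in $\Gamma_0$ by
$$c_i(ee')=c(\ell^i\,ee'\,\ell^{a-i}\,\bar\ell^a).$$
By (a), $c_i$ is flat for $U$. By (b), it is supported on the paths $e\bar e$, so we write $c_i(e\bar e)=g(e)w(e)^{1/2}$. By (C2), flatness reads $U_{uv}\operatorname{diag}(g)U_{uv}^*=\operatorname{diag}(g)$. So $g(e)=g(f)$ whenever $U(e,f)\ne0$.

By (c), $g$ takes a single value $g_v$ on the loops of $\Gamma_0$ at $v$. If $e$ is not a loop and $v$ is any vertex, then (C1) and Definition 2.5 give a loop $f$ at $v$ with $U(e,f)\ne0$. Thus $g(e)=g_v$. So $g$ is constant, and $c_i$ is a multiple of the cup of $\Gamma_0$.

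Let $d^i$ be the diagram which joins the points $i+1$ and $i+2$, and joins the remaining $2a$ points by nested strings. Then $(d^i)_j$ is the cup for $j=i$, and is zero otherwise. After subtracting a combination of the $d^i$, we may assume that all $c_i$ vanish.

*Step 2.* We claim that $c(\eta\bar\ell^a)=0$ for every path $\eta$ of length $a+2$. By (b), only the paths $\eta=\ell^ie\bar e\ell^{a-i}$ can contribute. By Step 1, only the paths $\eta=\ell^j\bar\ell\ell^{a+1-j}$ remain.

Let $k$ be a loop of $\Gamma_0$ at the base vertex. The map $k\mapsto\bar\ell$, $\ell\mapsto-k$, extended by zero, lies in the complexified Lie algebra of the group in (c). Apply it as a derivation to $\ell^jk\ell^{a+1-j}\bar\ell^a$. The result is annihilated by $c$. It equals $\ell^j\bar\ell\ell^{a+1-j}\bar\ell^a$ minus paths $\eta\bar\ell^a$ in which $\eta$ contains $k$. Since $c$ vanishes on the latter, the claim follows.

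*Step 3.* Bend the last $a$ strings to regard $c$ as a morphism $C\colon\mathcal H_a\to\mathcal H_{a+2}$. Let $x\in X_0^a$ have the single nonzero entry $p_v^0$, at the path $\ell_v^a$. By Step 2, $Cx=0$.

By the induction hypothesis, $C^*C$ is a combination of Temperley–Lieb diagrams. Every cap kills $x$, since $\ell\ne\bar\ell$. So the coefficient of the identity in $C^*C$ is zero, and hence $Cf_a=0$ for the Jones–Wenzl projection $f_a$.

Now $C=C(1-f_a)$, and $1-f_a$ is zero or a combination of diagrams which factor through $\mathcal H_{a-2}$. Morphisms $\mathcal H_{a-2}\to\mathcal H_{a+2}$ are Temperley–Lieb by the induction hypothesis. Therefore so is $C$. $\square$

## 3 A mixing connection

Fix $\delta\ge2600$, and write $\delta-2=4\theta+L$ with $\theta\in[69,70)$ and $L\in\mathbb N$. Put $H=(\mathbb Z/2)^2$ and $I=\{1,\dots,71\}\times H\times H$. Then $L\ge 2272=2|I|$.

### 3.1 The graph

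We choose weights greedily, in the spirit of Shearer [Sh]. For $n\ge0$, let $w_n\in[3/5,14/15)$ be the unique number for which
$$a_n=\theta-3w_n-3/w_{n-1}$$
is an integer. The last term is omitted when $n=0$.

Let $\Lambda$ have vertices $0,1,2,\dots$, three edges from $n$ to $n+1$, their three reverses, and $a_n$ self-conjugate loops at $n$. Put $\mu_{n+1}=w_n\mu_n$. These weights decay geometrically, so we can normalize them to make $\Lambda$ a weighted graph of modulus $\theta$. From the range of $w_n$ we get:

- every vertex has at least $61$ loops and at most $71$ outgoing edges;
- $w(e)\in(1/2,1)\cup(1,2)$ if $e$ is not a loop.

To form $\Gamma_0$, replace each edge $e$ of $\Lambda$ by four *active* edges $(e,i)$, $i\in H$, with $\overline{(e,i)}=(\bar e,i)$. Then add $L$ self-conjugate *passive* loops at each vertex. The modulus of $\Gamma_0$ is $\delta-2$.

### 3.2 Stochastic kernels on circles

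Let $D\subset\mathbb R$ be the countable dense subgroup generated by the numbers $\mu_u\mu_v$. Take $F=L^\infty(\mathbb R)\rtimes D$, with the trace given by Lebesgue measure. We discard the null set $D$ from $\mathbb R$.

A *kernel* is a bounded Borel matrix $P(x,y)$, supported on $\{x-y\in D\}$, with boundedly many nonzero entries in each row and column. Kernels define elements of $F$, compatibly with matrix multiplication and adjoints. Let $Z_{uv}=Z_{vu}=[0,\mu_u\mu_v)$, regarded as a circle, and let $z_{uv}$ be its indicator function. Then (C0) holds.

We will use that a Borel graph of degree at most $d$ has a Borel coloring with $d+1$ colors [KST, Proposition 4.6].

**Lemma 3.1.** *For each edge $e$ and vertex $v$ of $\Lambda$, there is a kernel $P_{e,v}\ge0$ on $Z_{s(e)v}\times Z_{t(e)v}$, such that the following hold.*

- **(K1)** *Each column $P_{e,v}(\cdot,y)$ is a probability measure, and $P_{\bar e,v}(y,x)=w(e)^{-1}P_{e,v}(x,y)$.*
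- **(K2)** *Each column has at most three atoms. There is a Borel map $\kappa_{e,v}\colon Z_{s(e)v}\to H$ which is injective on the support of each column.*
- **(K3)** *For all $u,v$, the columns of the $P_{e,v}$ with $s(e)=u$ and the columns of the $P_{f,u}$ with $s(f)=v$ form the same multiset of measures on $Z_{uv}$.*

*Proof. Step 1: edges which are not loops.* At each vertex, order the outgoing non-loop edges as $e_1,\dots,e_J$, where $J\le6$. Put $\alpha_0=0$, $\alpha_j=w(e_1)+\dots+w(e_j)$, and $\alpha(e_j)=\alpha_{j-1}$. The essential point is that $\alpha_J\equiv\theta \pmod 1$ at every vertex.

Given a non-loop $e$ and a vertex $v$, let $h=\mu_{s(e)}\mu_v$ and $h'=\mu_{t(e)}\mu_v$. Let $\varphi=1_{[0,h]}*1_{[0,h']}$, a trapezoid like the one in Rieffel's projections [Ri]. Put $P_{e,v}(x,y)=\varphi(\zeta)/h$ if some $\zeta\in(0,h+h')$ satisfies
$$x\equiv h\alpha(e)+\zeta \pmod h,\qquad y\equiv h'\alpha(\bar e)+\zeta\pmod{h'},$$
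and put $P_{e,v}(x,y)=0$ otherwise. There is at most one such $\zeta$, since $h$ and $h'$ have no positive common multiple below $h+h'$. The $h'$-periodization of $\varphi$ is the constant $h$. Together with the symmetry of the definition, this gives (K1).

Write $[\alpha]$ for the unit mass at $h\alpha \bmod h$, and put
$$b_{\alpha,\beta}(\lambda)=\lambda[\alpha+\lambda]+(1-\lambda)[\beta+\lambda],\qquad B(\alpha,\beta)=\{b_{\alpha,\beta}(\lambda):0<\lambda<1\}.$$
Let $w=w(e)$, $\alpha=\alpha(e)$ and $\beta=\alpha+w$. If $w>1$, the columns of $P_{e,v}$ are $B(\alpha,\beta)$ together with some point masses. If $w<1$, they are the $b_{\alpha,\beta}(\lambda)$ with $1-w<\lambda<w$, together with
$$\lambda[\alpha+\lambda]+w[\beta+\lambda]+(1-w-\lambda)[\beta+w+\lambda],\qquad0<\lambda<1-w.\tag{3.1}$$

Disregard the point masses. Then each point lies in at most two columns, and the middle point of (3.1) lies in no other column. So each column meets at most two others. Also, each non-middle point shares a column with at most two other non-middle points. Color the non-middle points with three colors, and give the middle points the fourth. This proves (K2).

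*Step 2: symmetric blocks.* Fix $u,v$ and work on $Z_{uv}$. A *block* is a finite subset of one $D$-coset, with a symmetric stochastic matrix indexed by it. A *layer* is the kernel obtained from a Borel family of disjoint blocks by extending with the identity matrix. In this step, point masses are ignored when multisets are compared.

Let $\mathcal A_u$ be the multiset of columns of the $P_{e,v}$, for the non-loop edges $e$ leaving $u$. Using the numbers $\alpha_j$ of the vertex $u$, put
$$\mathcal S_u=\mathcal A_u+\sum_{j=1}^JB(\alpha_j,\alpha_{j-1}),\qquad \mathcal T_u=B(0,\theta)+\sum_{j=1}^JB(\alpha_j,\alpha_{j-1}).$$

We claim that $\mathcal S_u$ consists of the columns of $18$ layers. Consider one edge, together with the corresponding term $B(\beta,\alpha)$. A two-point column $b_{\alpha,\beta}(\lambda)$ and the measure $b_{\beta,\alpha}(\lambda)$ are the columns of the first matrix below. The measures $b_{\beta,\alpha}(\lambda)$, (3.1) and $b_{\beta,\alpha}(\lambda+w)$ are the columns of the second, where $\lambda'=1-w-\lambda$:
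$$\begin{pmatrix}\lambda&1-\lambda\\1-\lambda&\lambda\end{pmatrix},\qquad\begin{pmatrix}1-\lambda&\lambda&0\\ \lambda&w&\lambda'\\0&\lambda'&1-\lambda'\end{pmatrix}.$$
This uses each member of $B(\beta,\alpha)$ once. By Step 1, each of these blocks meets at most two others. So three layers suffice for each of the at most six edges.

We claim next that $\mathcal T_u$ consists of the columns of $43$ layers. Its terms correspond to the steps of the closed walk $\alpha_0\to\alpha_J\to\alpha_{J-1}\to\dots\to\alpha_0$ in $\mathbb R/\mathbb Z$. Split this walk into simple cycles, whose lengths have sum at most $7$.

For a simple cycle $(\beta_i)_{i\in\mathbb Z/q}$ and $0<\lambda<1$, the measures $b_{\beta_i,\beta_{i+1}}(\lambda)$ are the columns of the symmetric matrix
$$\big(\lambda\,\delta_{i+j,0}+(1-\lambda)\,\delta_{i+j,1}\big)_{i,j\in\mathbb Z/q}$$
on the points $\beta_i+\lambda$. As $\lambda$ varies, each such block meets at most $q(q-1)$ others. So this cycle needs at most $q^2-q+1\le 43q/7$ layers, which proves the claim.

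In all these layers, each point shares a column with at most two other points. So they satisfy (K2).

*Step 3: loops.* Define $\mathcal A_v,\mathcal S_v,\mathcal T_v$ on the same circle by exchanging $u$ and $v$. For the loops $e$ at $u$, let the $P_{e,v}$ be the $43$ layers of $\mathcal T_u$, the $18$ layers of $\mathcal S_v$, and identity kernels for the remaining loops. These are symmetric, so (K1) holds.

Up to point masses, the first multiset in (K3) is
$$\mathcal A_u+\mathcal T_u+\mathcal S_v=\mathcal S_u+B(0,\theta)+\mathcal S_v ,$$
which is symmetric in $u$ and $v$. By (K1), both multisets put total mass $\sum_{s(e)=u}w(e)=\theta$ at every point. So their point masses agree as well. $\square$

### 3.3 From kernels to unitaries

Number the edges of $\Lambda$ leaving each vertex by distinct integers $\nu(e)\in\{1,\dots,71\}$. For an active edge $\epsilon=(e,i)$ and a label $l=(n,a,b)\in I$, define a kernel
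$$G_v(\epsilon,l)(x,y)=\begin{cases}\sqrt{P_{e,v}(x,y)}&\text{if } n=\nu(e),\ \kappa_{e,v}(x)=a+i,\ \kappa_{\bar e,v}(y)=b,\\0&\text{otherwise.}\end{cases}$$
Let $\pi_\epsilon(n,a,b)=(n',b+i,a+i)$, where $n\mapsto n'$ exchanges $\nu(e)$ and $\nu(\bar e)$. Then $\pi_\epsilon=\pi_{\bar\epsilon}$ is an involution of $I$, and (K1) gives
$$G_v(\bar\epsilon,\pi_\epsilon l)=w(\epsilon)^{-1/2}\,G_v(\epsilon,l)^*.\tag{3.2}$$

Label the passive loops at each vertex by $I\sqcup I\sqcup I_0$, where $|I_0|=L-2|I|$. Let $G_{uv}$ be the matrix whose columns are indexed by the active $\epsilon$ with $s(\epsilon)=u$, and whose rows are indexed by the passive labels. Its entries are $G_v(\epsilon,l)$ on the first copy of $I$, and zero elsewhere.

**Lemma 3.2.** *The matrix $G_{uv}$ is an isometry. There is $W_{uv}\in M_L(z_{uv}Fz_{uv})$, with every entry self-adjoint, such that*
$$W_{uv}W_{uv}^*=1-G_{uv}G_{uv}^*,\qquad W_{uv}^*W_{uv}=1-G_{vu}G_{vu}^*.$$

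*Proof.* The matrix $G_{uv}$ sends the basis vector $(e,i,y)$ to the unit vector
$$\sum_x\sqrt{P_{e,v}(x,y)}\;|x\rangle\otimes|\nu(e),\,\kappa_{e,v}(x)+i,\,\kappa_{\bar e,v}(y)\rangle .$$
A point of its support determines $e$ and $i$. It also determines $y$, by (K2) for $\bar e$. So these vectors have disjoint supports, and $G_{uv}$ is an isometry.

Identify $H$ with its dual. Let $\Omega\in M_L(\mathbb R)$ be the orthogonal matrix which acts on the first copy of $I$ by the Fourier transform in the middle coordinate, and acts trivially on the other labels. Taking Fourier transforms in $i$, we see that the range of $\Omega G_{uv}$ has the orthonormal basis
$$\xi_{e,y,\chi}\otimes|\nu(e),\chi,\kappa_{\bar e,v}(y)\rangle,\qquad \xi_{e,y,\chi}=\sum_x\chi(\kappa_{e,v}(x))\sqrt{P_{e,v}(x,y)}\;|x\rangle .$$
Thus $\Omega G_{uv}G_{uv}^*\Omega^t=\operatorname{diag}(r_l)\oplus0\oplus0$. Here $r_l$ is the sum of the projections onto the lines $\mathbb C\xi_{e,y,\chi}$ which carry the label $l$. Define $r'_l$ in the same way from $G_{vu}$.

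Any three distinct elements of $H$ are affinely independent. So, by (K2), as $\chi$ varies, all sign patterns on the support of a column occur equally often, up to a global sign. Hence the multiset of four lines $\{\mathbb C\xi_{e,y,\chi}\}_\chi$ depends only on the column.

By (K3), each line therefore occurs the same finite number of times for $G_{uv}$ and for $G_{vu}$. Match the occurrences in order, using Borel linear orders on the sets of triples $(e,y,\chi)$. Let $Q(l',l)$ be the sum of the projections onto the lines whose matched occurrences have label $l$ for $G_{uv}$ and label $l'$ for $G_{vu}$. These kernels are projections, with $\sum_{l'}Q(l',l)=r_l$ and $\sum_lQ(l',l)=r'_{l'}$. Put
$$W_0=\begin{pmatrix}0&\operatorname{diag}(1-r_l)&0\\ \operatorname{diag}(1-r'_{l'})&(Q(l',l))_{l',l}&0\\0&0&1\end{pmatrix}.$$
The entries in each row, and in each column, are mutually orthogonal projections. Hence
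$$W_0W_0^*=\operatorname{diag}(1-r_l)\oplus1\oplus1,\qquad W_0^*W_0=\operatorname{diag}(1-r'_l)\oplus1\oplus1 .$$
Take $W_{uv}=\Omega^tW_0\Omega$. Its entries are self-adjoint because $\Omega$ is real. $\square$

From now on, $e$ and $f$ denote edges of $\Gamma_0$. For $s(e)=u$ and $t(f)=v$, define $U^\circ(e,f)$ as the entry in row $f$ and column $e$ of
$$U^\circ_{uv}=\begin{pmatrix}0&G_{vu}^*\\G_{uv}&W_{uv}\end{pmatrix}.$$
Active edges are listed first, and the active row $f$ corresponds to the column $\bar f$ of $G_{vu}$. By Lemma 3.2, $U^\circ$ satisfies (C1).

### 3.4 Correcting the labels

Let $\Sigma=\operatorname{Sym}(I)$ permute the first copy of $I$ at every vertex, and fix all other edges. Put $\pi_e=1$ for passive $e$. Then $\pi_{\sigma e}=\pi_e$ for all $\sigma\in\Sigma$, and
$$U^\circ(\pi_f\bar e,\pi_e\bar f)=\sqrt{w(f)/w(e)}\;U^\circ(e,f)^*.\tag{3.3}$$
Indeed, if exactly one of $e,f$ is active, this is (3.2). If both are passive, it is the self-adjointness in Lemma 3.2. If both are active, both sides vanish.

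So (C2) holds up to permutations of labels. We remove these by passing to a finite cover, an idea familiar from Leighton's theorem [Le]. Let $E_{\sigma,\sigma'}$ be the matrix units of $B(\ell^2\Sigma)$, which we give its normalized trace. Replace $z_{uv}$ by $z_{uv}\otimes1\otimes1$, and put
$$U(e,f)=\sum_{\sigma,\rho\in\Sigma}U^\circ(\sigma^{-1}e,\rho^{-1}f)\otimes E_{\sigma\pi_f,\sigma}\otimes E_{\rho,\rho\pi_e}.$$

**Lemma 3.3.** *$U$ is a mixing connection on $\Gamma_0$.*

*Proof.* Condition (C0) is unchanged. Consider the direct sum, over $\sigma$ and $\rho$, of the permuted copies of $U^\circ_{uv}$. We obtain $U_{uv}$ from it by multiplying row $f$ on the left by the unitary $1\otimes\sum_\sigma E_{\sigma\pi_f,\sigma}\otimes1$, and column $e$ on the right by the unitary $1\otimes1\otimes\sum_\rho E_{\rho,\rho\pi_e}$. So (C1) holds.

By (3.3),
$$\sqrt{w(f)/w(e)}\;U(e,f)^*=\sum_{\sigma,\rho}U^\circ(\pi_f\sigma^{-1}\bar e,\pi_e\rho^{-1}\bar f)\otimes E_{\sigma,\sigma\pi_f}\otimes E_{\rho\pi_e,\rho}.$$
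Substituting $\sigma\pi_f$ for $\sigma$ and $\rho\pi_e$ for $\rho$ turns the right side into $U(\bar e,\bar f)$. This is (C2). Finally, all $z_{uv}$ are nonzero, and $U(e,f)=0$ when both edges are active. $\square$

*Proof of Theorem 1.4.* Combine Lemma 3.3 with Proposition 2.6. $\square$

*Proof of Corollary 1.5.* For (1), take the inclusion $R\subset\operatorname{End}(\mathcal H_R)$.

For (2), recall that two countable fusion subalgebras of $\mathsf{Bim}(R)$ become free after conjugating one of them by a suitable automorphism [Va, Theorem 5.1]. Freeness means that alternating products of nontrivial simple objects are simple and pairwise inequivalent. Apply this successively to realizations of the individual colors. The simple objects of the colored category are the alternating products of Jones–Wenzl projections, so the resulting functor is fully faithful. $\square$

## 4 Factors with prescribed bimodule category

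In this section $N=L(\mathbb F_\infty)$, and we regard $\mathsf C$ as a full subcategory of $\mathsf{Bim}(N)$. This is possible by [BHP].

### 4.1 A rigid extension of $N$

An $A$–$B$ bimodule $K$ over tracial algebras is *right finite* if $\dim(K_B)<\infty$. It is *weakly mixing* if it has no nonzero right finite subbimodule. Equivalently, $K\otimes_B\overline K$ has no nonzero $A$-central vector. In that case every $K\otimes_BK'$ is weakly mixing [Bo, Appendix A]. We call $K$ *coarse* if it embeds in a multiple of $L^2(A)\otimes L^2(B)$. When $A$ is diffuse, coarse bimodules are weakly mixing.

Let $P=L(G)$, where $G$ is an infinite torsion-free hyperbolic group with property (T). We use the following results.

- **(F1)** Every $P$–$N$ bimodule is weakly mixing, since $P$ embeds in no amplification of $N$ [CJ]. Every $N$–$R$ bimodule is weakly mixing, since $N$ is not injective.
- **(F2)** Let $B=B_1*_{B_0}B_2$ be a tracial amalgamated free product. Every right finite $P$–$B$ bimodule is a direct sum of subbimodules of bimodules $L\otimes_{B_i}L^2(B)$, where $L$ is a right finite $P$–$B_i$ bimodule. This is the bimodule form of the theorem that property (T) subalgebras intertwine into $B_1$ or $B_2$ [IPP, Sections 4–5].
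- **(F3)** There is a countable set $\mathcal F$ of irreducible right finite $P$–$P$ bimodules such that every right finite $P$–$P$ bimodule is a direct sum of members of $\mathcal F$ [Io, Remarks 10.8].
- **(F4)** Let $B$ be a separable $II_1$ factor and $K$ a separable $B$–$B$ bimodule, with space of central vectors $K^B$. There is a hyperfinite subfactor $R_0\subset B$ such that $K\ominus\overline{\operatorname{span}}\,R_0K^B$ is a coarse $R_0$–$R_0$ bimodule [FIT, Theorem F].

The group $G$ contains a malnormal copy of $\mathbb F_2$ [Ka], and $\mathbb F_2$ contains a malnormal copy of $\mathbb F_\infty$. This gives an inclusion $N\subset P$ for which $L^2(P)\ominus L^2(N)$ is coarse.

**Lemma 4.1.** *There are hyperfinite subfactors $R_1,R_2\subset P$ such that, for all $L,L'\in\mathcal F$ and $i,j\in\{1,2\}$:*

1. *$L$ is weakly mixing as an $R_i$–$N$ bimodule.*
2. *$L$ is coarse as an $R_i$–$R_j$ bimodule, unless $L\cong L^2(P)$ and $i=j$. In that case, $L^2(P)\ominus L^2(R_i)$ is coarse.*
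3. *If $i\ne j$, then $L\otimes_P\overline{L'}$ is coarse as an $R_i$–$R_j$ bimodule.*

*Proof.* Apply (F4) to the direct sum of all $L\otimes_N\overline L$ and all $L\otimes_P\overline{L'}$. This gives $R_0\subset P$. By (F1), $L\otimes_N\overline L$ has no nonzero central vector, so it is coarse over $R_0$. The same holds for each $L\not\cong L^2(P)$, and $L^2(P)\ominus L^2(R_0)$ is coarse too. Each $L\otimes_P\overline{L'}$ is the sum of a coarse bimodule and a multiple of $L^2(R_0)$.

Now apply (F4) to $R_0$ and $L^2(R_0)\oplus{}_\alpha L^2(R_0)$, where $\alpha$ is an outer automorphism. This gives $R_1\subset R_0$, and we put $R_2=\alpha(R_1)$. Then $L^2(R_0)\ominus L^2(R_i)$ is coarse over $R_i$, and $L^2(R_0)$ is a coarse $R_i$–$R_j$ bimodule for $i\ne j$. The three statements follow. $\square$

Let $P_1,P_2$ be copies of $P$, and identify $R_i\subset P_i$ with $R$. Put $Q=P_1*_RP_2$, with $N\subset P_1\subset Q$.

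### 4.2 The factor $M$ and its bimodules

Let $x,y,z$ range over a set $\mathcal I$ of representatives of the simple objects of $\mathsf C$, and put $\Xi=\bigoplus_xx$. Let $\mathcal N=\operatorname{End}(\Xi_N)$, with its canonical trace, and let $p_x\in\mathcal N$ be the projection onto $x$. The left action of $N$ gives $\mathcal D=\ell^\infty(\mathcal I)\,\overline\otimes\,N\subset\mathcal N$. Put
$$\mathcal Q=\ell^\infty(\mathcal I)\,\overline\otimes\,Q,\qquad\mathcal M=\mathcal N*_{\mathcal D}\mathcal Q,\qquad M=p_1\mathcal Mp_1,\qquad\Phi(X)=X\otimes_NL^2(M),$$
using the trace-preserving expectations.

Since $p_1$ has central support $1$ in $\mathcal N$, we have $\mathcal M=\operatorname{End}(\Phi(\Xi)_M)$. So each $\Phi(x)$ is a $Q$–$M$ bimodule. By semisimplicity, so is each $\Phi(X)$, naturally in $X\in\mathsf C$.

For a left $M$-module $K$, the space $\Xi\otimes_NK=\Phi(\Xi)\otimes_MK$ is the corresponding $\mathcal M$-module. Since $\mathcal N$ and $\mathcal Q$ generate $\mathcal M$, we have the following criterion.

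$(*)$ *An $N$-linear map $T\colon K\to K'$ of left $M$-modules is $M$-linear if and only if every $1_x\otimes T\colon\Phi(x)\otimes_MK\to\Phi(x)\otimes_MK'$ is $Q$-linear.*

**Lemma 4.2.** *The left action of $Q$ on $\Phi(Y)$ extends to $M$, and this makes $\Phi$ a unitary tensor functor.*

*Proof.* Let $Y\neq0$ and $Z=\Xi\otimes_NY$. Each simple object occurs in $Z$ with finite nonzero multiplicity. Put $\mathcal A=\operatorname{End}({}_NZ_N)$. Amplifying $\mathcal M$ by these multiplicities gives
$$\operatorname{End}(\Phi(Z)_M)=\operatorname{End}(Z_N)*_{\mathcal A\overline\otimes N}(\mathcal A\,\overline\otimes\,Q).$$

Embed $\mathcal N$ in $\operatorname{End}(Z_N)$ by $a\mapsto a\otimes1_Y$. This scales the trace by a constant. It maps $\ell^\infty(\mathcal I)$ into $\mathcal A$, so it also gives an inclusion $\mathcal Q\subset\mathcal A\,\overline\otimes\,Q$.

The expectation onto $\mathcal N$ maps $\mathcal A$ into $N'\cap\mathcal N=\ell^\infty(\mathcal I)$, and hence maps $\mathcal A\,\overline\otimes\,N$ into $\mathcal D$. The expectation onto $\mathcal A\,\overline\otimes\,N$ maps $\mathcal Q$ into $\mathcal D$. So $\mathcal N\ominus\mathcal D$ and $\mathcal Q\ominus\mathcal D$ are both orthogonal to $\mathcal A\,\overline\otimes\,N$. It follows that $\mathcal N$ and $\mathcal Q$ are free over $\mathcal D$, so they generate a normal copy of $\mathcal M$ acting on $\Xi\otimes_N\Phi(Y)$.

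Cutting by $p_1$ gives the action of $M$ on $\Phi(Y)$. By construction, the identification $\Phi(X)\otimes_M\Phi(Y)=\Phi(X\otimes Y)$ is $Q$-linear. Hence $\Phi(x)\otimes_M\Phi(X)\otimes_M\Phi(Y)$ and $\Phi(x)\otimes_M\Phi(X\otimes Y)$ are both identified $Q$-linearly with $\Phi(x\otimes X\otimes Y)$. By $(*)$, the first identification is $M$-linear. Morphisms of $\mathsf C$ become $M$-linear, again by $(*)$. $\square$

### 4.3 There are no other bimodules

Sorting reduced words gives the following decompositions. Here $\bullet$ stands for a bimodule whose form is irrelevant, and the acting algebras are shown on the right.
$$p_xL^2(\mathcal M)p_y\cong\delta_{x,y}L^2(Q)\oplus\big(L^2(Q)\otimes_N\bullet\big)\qquad(Q,Q)\tag{4.1}$$
$$p_xL^2(\mathcal M)p_y\cong(x\otimes\bar y)\oplus\bigoplus_z(x\otimes\bar z)\otimes_N\big(L^2(Q)\ominus L^2(N)\big)\otimes_N\bullet\qquad(N,N)\tag{4.2}$$
$$L^2(Q)\cong\delta_{j,k}L^2(P_j)\oplus\big(L^2(P_j)\otimes_R\bullet\big)\qquad(P_j,P_k)\tag{4.3}$$
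$$L^2(Q)\cong L^2(P_1)\oplus\bigoplus_j\big(L^2(P_j)\ominus L^2(R)\big)\otimes_R\bullet\qquad(R,P_1)\tag{4.4}$$

**Lemma 4.3.** *Let $B=N$ or $B=R$. Every bounded $B$–$M$ bimodule map $\Phi(y)\to\Phi(x)$ is scalar if $x=y$, and is zero otherwise.*

*Proof.* Such a map is a $B$-central vector in $p_xL^2(\mathcal M)p_y$.

Let $B=N$. By (4.3), (F1) and the choice of $N\subset P$, the bimodule $L^2(Q)\ominus L^2(N)$ is weakly mixing. By Frobenius reciprocity, a nonzero central vector in the $z$-th summand of (4.2) would give a nonzero map from the bifinite bimodule $z\otimes\bar x$ into a weakly mixing one. This is impossible. So central vectors lie in $x\otimes\bar y$, and the claim follows.

Let $B=R$. By (4.4) and Lemma 4.1, $L^2(Q)$ is weakly mixing as an $R$–$N$ bimodule, and its $R$-central vectors are scalars. Now apply (4.1). $\square$

In particular, $N'\cap M=\mathbb C$, so $M$ is a $II_1$ factor, and $\Phi$ is fully faithful. Its values are bifinite, because tensor functors preserve duals.

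**Lemma 4.4.** *Every right finite $Q$–$M$ bimodule $K$ is a direct sum of bimodules $\Phi(x)$.*

*Proof.* Fix $i\in\{1,2\}$. Choose a projection $q\in\mathcal D$ of finite trace with every $qp_x\ne0$. Then $q\mathcal Mq=q\mathcal Nq*_{q\mathcal Dq}q\mathcal Qq$ is an amplification of $M$. Apply (F2) to this free product, where (F1) excludes the first factor. Then apply (F2) to $Q=P_1*_RP_2$, and use (F3). We find that, as a $P_i$–$M$ bimodule, $K$ is a direct sum of subbimodules of bimodules
$$L\otimes_{P_j}\Phi(x),$$
where $L\in\mathcal F$ is regarded as a $P_i$–$P_j$ bimodule. Call $L$ *standard* if $j=i$ and $L\cong L^2(P)$.

Suppose that a nonzero summand comes from a nonstandard $L$. It has a nonzero projection onto some summand of the decomposition of $K$ over $P_{3-i}$, contained in $L'\otimes_{P_k}\Phi(y)$, say. This projection is $R$–$M$ linear. So there is a nonzero $R$-central vector in
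$$L\otimes_{P_j}p_xL^2(\mathcal M)p_y\otimes_{P_k}\overline{L'}.$$
By Lemma 4.1 and (4.3), $L\otimes_{P_j}L^2(Q)$ is weakly mixing as an $R$–$N$ bimodule. So by (4.1), the vector lies in $L\otimes_{P_j}L^2(Q)\otimes_{P_k}\overline{L'}$. By (4.3) and Lemma 4.1(2), we get $j=k$, and the vector lies in $L\otimes_P\overline{L'}$. This contradicts Lemma 4.1(3).

So only standard $L$ occur. By Lemma 4.3, each $\Phi(x)$ is an irreducible $P_i$–$M$ bimodule. Hence, for $i=1,2$, there is a $P_i$–$M$ linear unitary $T_i$ from a direct sum of bimodules $\Phi(x)$ onto $K$. The map $T_2^*T_1$ is $R$–$M$ linear, so it is $Q$-linear by Lemma 4.3. Therefore $T_1$ is $P_2$-linear as well, and so it is $Q$-linear. $\square$

*Proof of Theorem 1.2.* It remains to prove that $\Phi$ is essentially surjective. Let $K\in\mathsf{Bim}(M)$. Lemma 4.4 gives a $Q$–$M$ linear unitary $T\colon\bigoplus_n\Phi(x_n)\to K$.

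For each $x$, the source and target of $1_x\otimes T$ are, as $Q$–$M$ bimodules, direct sums of bimodules $\Phi(z)$. This follows from Lemma 4.2 for the source, and from Lemma 4.4 for the target $\Phi(x)\otimes_MK$. The map $1_x\otimes T$ is $N$–$M$ linear, so it is $Q$-linear by Lemma 4.3.

By $(*)$, $T$ is $M$-linear. The sum is finite because $K$ is bifinite. Thus $K\cong\Phi(\bigoplus_nx_n)$. $\square$
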